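\documentclass[11pt]{amsart}
\usepackage{times,amsmath,amssymb,amsthm,enumerate}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}
\newcommand{\HH}{\mathbb H}
\newcommand{\KK}{\mathbb K}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\begin{document}

\title[The Rank Theorem in Free Entropy]{The Rank Theorem in Free Entropy: \\ Covering Bounds and Hyperbolic Volume}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For a finite tuple $X$ in a tracial von Neumann algebra and any finite tuple $F$ of $*$-polynomials, the covering entropy of $X$ is bounded at every scale by that of $F(X)$, a truncated logarithmic determinant of the derivative $D^sF(X)$, and an explicit constant. This contains both of Jung's rank theorems and proves the extension to $F(X)\neq0$ which he proposed. The constant is then shown to have the correct order of magnitude. There are universal $c,C>0$ such that for every torsion-free lattice $\Gamma<\mathrm{PSL}_2(\mathbb C)$ the $1$-bounded entropy of $L(\Gamma)$ satisfies
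\[
c\cdot\vol(\Gamma\backslash\HH^3)\ \le\ h(L(\Gamma))\ \le\ C\cdot\vol(\Gamma\backslash\HH^3).
\]
Thus $L(\Gamma)$ determines the hyperbolic volume up to a universal factor and has trivial fundamental group. In particular, the entropy which Jung proved finite for sofic, left-orderable, nonfree groups on two generators takes arbitrarily large values on that class.
\end{abstract}
\maketitle

\section{Introduction}

Let $F:\mathbb R^n\to\mathbb R^m$ be a polynomial map and $E$ a bounded set on which $DF$ has constant rank. The rank theorem bounds the dimension of $E$ by the dimension of $F(E)$ plus the nullity of $DF$. Dimension is only the leading term in the logarithm of a covering number, and two questions lie beyond it. How large can the next term be? When a fiber of $F$ is finite, how many points does it have? The first question concerns the degree of $F$ and the small singular values of $DF$. The second requires a way of producing solutions.

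Jung \cite{J} carried the rank theorem over to matricial microstates. Let $X$ be an $n$-tuple in a tracial von Neumann algebra, $F$ a tuple of $*$-polynomials, and $\alpha$ the nullity of the derivative $D^sF(X)$. He proved that
\begin{equation}\label{dim}
\delta_0(X)\le\alpha+\delta_0(F(X):X).
\end{equation}
If $F(X)=0$ and $D^sF(X)$ is of determinant class, he proved further that $X$ is $\alpha$-bounded, meaning that its covering entropy satisfies $\KK_\epsilon(X)\le\alpha|\log\epsilon|+O(1)$. When $\alpha=1$, unitary conjugation accounts for the leading term, and what remains counts microstates up to conjugacy. This count is Hayes's $1$-bounded entropy $h$ \cite{H}, a von Neumann algebra invariant. We take up both of the questions above in this setting.

\subsection{Covering Bounds, Group von Neumann Algebras, and Volume}

Suppose $F$ has $p$ entries. Write $\nu$ for the spectral distribution of $|D^sF(X)|$, normalized to have mass $2n$, so that $\alpha=\nu(\{0\})$. Fix $R\ge1$ strictly larger than the norms of the entries of $X$. Fix $\kappa\ge\max(1,\deg F)$ such that
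\begin{equation}\label{kappa}
\|DF(x)\|\le\kappa,\qquad \|DF(x)-DF(y)\|\le\kappa\|x-y\|_\infty
\end{equation}
for tuples of matrices of every size with $\|x\|_\infty,\|y\|_\infty\le R+1$. The norms on the left are operator norms with respect to $\|\cdot\|_2$.

\begin{theorem}\label{A}
For $0<\epsilon<1$ and $\rho=\sqrt n\,\epsilon$,
\[
\KK_{2\rho}(X)\le\KK_\rho(F(X):X)-\int\log\max(t,\epsilon)\,d\nu(t)+2n\log(80\kappa^3R)+2p.
\]
\end{theorem}

The integral term is $\alpha|\log\epsilon|+o(|\log\epsilon|)$, which recovers \eqref{dim}. It is $\alpha|\log\epsilon|+O(1)$ exactly when $D^sF(X)$ is of determinant class. This gives the statement proposed in \cite[Remark 6.10]{J}.

\begin{corollary}
If $D^sF(X)$ is of determinant class and $F(X)$ is $\beta$-bounded, then $X$ is $(\alpha+\beta)$-bounded.
\end{corollary}

Jung's application was that $L(\Gamma)$ is strongly $1$-bounded, equivalently $h(L(\Gamma))<\infty$, if $\Gamma$ is a sofic, left-orderable, nonfree group on two generators. Shlyakhtenko \cite{S2} obtained the same conclusion for infinite, finitely presented, sofic groups with vanishing first $L^2$-Betti number; another proof is in \cite{HJK1}. He has since proved the converse for this class \cite{S3}, and Son \cite{Son} has shown that all one-relator groups are sofic. These results decide when $h(L(\Gamma))$ is finite. They do not say how large it then is, or whether it differs from zero. The point has become more pressing now that the free group factors are known to be isomorphic \cite{O}, so that $\delta_0$ is not an invariant.

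Our main result determines $h$ up to a universal factor for hyperbolic $3$-manifolds.

\begin{theorem}\label{B}
There are universal constants $c,C>0$ such that, if $\Gamma$ is the fundamental group of a complete orientable hyperbolic $3$-manifold of finite volume $V$, then
\[
cV\le h(L(\Gamma))\le CV.
\]
\end{theorem}

\begin{corollary}\label{C}
Let $\Gamma,\Gamma'$ be such groups, with volumes $V,V'$.
\begin{enumerate}[(1)]
\item If $L(\Gamma)\simeq L(\Gamma')$, then $V'\le(C/c)V$.
\item The factor $L(\Gamma)$ has trivial fundamental group.
\item The sofic, left-orderable, one-relator groups on two generators give infinitely many pairwise nonisomorphic strongly $1$-bounded factors, with arbitrarily large $1$-bounded entropy.
\end{enumerate}
\end{corollary}

The upper bound in Theorem \ref{B} comes from Theorem \ref{A} with $\kappa,R$ bounded and $n,p=O(V)$. The lower bound therefore shows that the constant in Theorem \ref{A} must grow linearly with $n+p$.

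We expect that $h(L(\Gamma))=V/6\pi$, the negative of the $L^2$-torsion of $\Gamma$ \cite{LS}. We have not proved this: the constants obtained below do not match.

\subsection{Technical Overview}

Theorem \ref{A} is proved in Section 3. The iteration over scales in \cite{J} is replaced by one application of the area formula and B\'ezout's theorem, a method familiar from the metric theory of semialgebraic sets \cite{YC}.

The lower bound is harder. A representation of $\Gamma$ is the same as an equivariant flat connection on $\HH^3$. One would like to move it by free noise directed along an $\ell^2$-cocycle, as in the work of Shlyakhtenko and Dabrowski \cite{S1,D,S3}. Here the first $L^2$-Betti number vanishes, and we use approximate cocycles in place of exact ones. They move the connection a definite distance, but leave a little curvature behind. The linearized equation for removing this curvature has no bounded inverse.

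Section 4 removes the curvature by a quadratic effect. Primitives of the curvature, one for each point at infinity, express it up to an exact form and a small error as the It\^o product of two noises. Running these noises together damps the curvature faster than it creates new curvature. Cancelling an error by a quadratic term is Nash's idea \cite{N}. The outcome is that every almost flat connection is close to a flat one in a free extension, with estimates independent of $\Gamma$.

Section 5 converts the resulting flat connection into random microstates and counts their orbits with a martingale estimate. The general link between concentration and $1$-bounded entropy is due to Hayes, Jekel, Nelson and Sinclair \cite{HJNS}. Section 6 contains the upper bound for groups and the applications.

\section{Preliminaries}

\subsection{Notation}
All traces are faithful, normal and normalized, and are written $\tau$, or $tr_k$ on $M_k(\mathbb C)$. For a tuple $x$ put $\|x\|_2^2=\sum_i\tau(x_i^*x_i)$ and $\|x\|_\infty=\max_i\|x_i\|$. The letters $c,C$ denote positive universal constants which may change from line to line. In particular, they never depend on $\Gamma$.

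\subsection{Microstates}
For a neighborhood $\mathcal O$ of the $*$-distribution of $X$, let $\mathcal M_k(\mathcal O)$ be the set of tuples of $k\times k$ matrices with norms at most $R$ and $*$-distribution in $\mathcal O$. If $K_\epsilon$ denotes the covering number for $\|\cdot\|_2$, then
\[
\KK_\epsilon(X)=\inf_{\mathcal O}\limsup_{k\to\infty}k^{-2}\log K_\epsilon(\mathcal M_k(\mathcal O)).
\]
The quantity $\KK_\epsilon(Y:X)$ is defined in the same way from the microstates for $Y$ which extend to $(Y,X)$. The cutoff is immaterial, and unitary microstates may be used when $X$ is unitary \cite[Proposition 2.3]{J}. Covering by $\epsilon$-neighborhoods of unitary conjugacy classes, in place of balls, defines $h_\epsilon(X)$. For diffuse $M=W^*(X)$, the number $h(M)=\sup_\epsilon h_\epsilon(X)$ does not depend on $X$, and it is less than $+\infty$ exactly when $M$ is strongly $1$-bounded \cite{H}.

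\subsection{Hyperbolic Space}
Write $\HH=\HH^3$ and let $S^2$ be its sphere at infinity. A point $z\in\HH$ identifies $S^2$ with the unit sphere of $T_z\HH$, and so gives it a round metric and a probability measure $\omega_z$. We write $d$ for the exterior derivative in $z$ and $d_\xi$ for that in $\xi\in S^2$. By conformal invariance, the bilinear form
\[
\mathcal D(f,g)=\int\langle d_\xi f,d_\xi g\rangle\,d\omega_z
\]
does not depend on $z$. We also use it for operator-valued functions. Let $\beta=\beta_\xi(z)$ be the Busemann function, decreasing toward $\xi$. For $v\in T_z\HH$ the function $d\beta(v)=-\langle v,\xi\rangle$ is a first spherical harmonic, and the Poisson kernel is $e^{-2\beta}$. Hence
\begin{equation}\label{poisson}
\mathcal D(d\beta(v),f)=2\int d\beta(v)f\,d\omega_z,\qquad \partial_v\omega_z=-2\,d\beta(v)\,\omega_z.
\end{equation}

\subsection{Connections}
Let $\Gamma<\mathrm{PSL}_2(\mathbb C)$ be a torsion-free lattice, with a trace-preserving action $\sigma$ on a von Neumann algebra $Q$. For a $Q$-valued form $a$ on $\HH$, let $|a|$ be the supremum of its operator norm over all points and unit tangent vectors. A \emph{connection} is a norm-smooth, skew-adjoint, $Q$-valued $1$-form $A$ with $\tau(A)=0$ and $g^*A=\sigma_g(A)$ for $g\in\Gamma$. Its covariant derivative is $d_A=d+[A,\cdot]$ and its curvature is $\Omega=dA+A\wedge A$. Note that $\tau(\Omega)=0$.

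Let $P(z,w)\in Q$ be the unitary parallel transport along the geodesic from $w$ to $z$. Define
\[
H_w(z)=\bigl(dP(z,w)+A(z)P(z,w)\bigr)P(w,z),\qquad a^w(z)=P(w,z)H_w(z)P(z,w).
\]
Thus $a^w$ is the connection form in the frame which is parallel along the rays from $w$.

\begin{lemma}\label{radial}
We have $|H_w|=|a^w|\le|\Omega|$ and $d_AH_w=\Omega+H_w\wedge H_w$. The holonomy $T=P(z,w)P(w,w')P(w',z)$ satisfies, with $r=\operatorname{dist}(w,w')$,
\[
\|T-1\|\le r|\Omega|,\qquad \Bigl\|T-1-\int_w^{w'}a^z\Bigr\|\le r^2|\Omega|^2.
\]
\end{lemma}

\begin{proof}
In the radial frame at distance $s_0$ from $w$, one has $a^w(v)=\int_0^{s_0}\Omega(\partial_s,J(s))\,ds$, where $J$ is the normal part of a Jacobi field. Since $|J(s)|\le|v|\sinh s/\sinh s_0$, the first bound follows. The form $A-H_w=-dP\,P^{-1}$ has zero curvature, which gives the identity. Finally, $T$ is the transport from $w'$ to $w$ for $a^z$.
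\end{proof}

\subsection{Free Stochastic Integrals}
Let $\mathcal H$ be the real Hilbert space $L^2(S^2;T^*S^2)\otimes L^2(\HH)$. Its elements are covector-valued functions of $(\xi,w)$, and $\mathrm{PSL}_2(\mathbb C)$ acts on it orthogonally. Let $S_t(\phi)$, $\phi\in\mathcal H$, be free Brownian motions with covariance $t\langle\phi,\psi\rangle$, free from $Q$. Let $Q_t$ be the algebra generated by $Q$ and these motions up to time $t$. Extend the action by $\sigma_gS_t(\phi)=S_t(g\phi)$.

Write $(a\otimes b)\#s=asb$ and $\ad(q)=q\otimes1-1\otimes q$. An \emph{integrand} at time $t$ is an element of the completion of $\mathcal H\odot Q_t\odot Q_t^{op}$ in the norm
\[
\tn{\Phi}^2=\Bigl\|\int\Phi\Phi^*\Bigr\|_{Q_t\bar\otimes Q_t^{op}},
\]
where we integrate over $(\xi,w)$ and contract the covectors. Note that $\tn\Phi^2\le\int\|\Phi\|^2$. The It\^o rule is $(a\,dS(\phi)\,b)(a'\,dS(\psi)\,b')=\langle\phi,\psi\rangle\,a\,\tau(ba')\,b'\,dt$. The resulting \emph{It\^o product} of two integrands has norm at most $\tn\Phi\,\tn\Psi$. For forms with values in integrands, $\wedge$ is taken with respect to this product, and $\tn\cdot$ includes a supremum over points and unit vectors.

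The following is the inequality of Biane and Speicher \cite{BS}. We repeat their argument, since we need it for a family of Brownian motions.

\begin{lemma}\label{bdg}
If $\Phi_s$ is a piecewise continuous family of integrands and $M_t=\int_0^t\Phi_s\#dS_s$ is a self-adjoint or skew-adjoint process, then $\|M_t\|^2\le8\int_0^t\tn{\Phi_s}^2ds$.
\end{lemma}

\begin{proof}
We may take $M$ self-adjoint. Put $m_j=\tau(|M_t|^j)$. It\^o's formula gives
\[
\dot m_{2p}=p\sum_{j=0}^{2p-2}(\tau\otimes\tau)\Bigl((M^j\otimes M^{2p-2-j})\int\Phi\Phi^*\Bigr)\le2p\,\tn\Phi^2\sum_{i+j=p-1}m_{2i}m_{2j}.
\]
We used $2m_{2i+1}m_{2j+1}\le m_{2i}m_{2j+2}+m_{2i+2}m_{2j}$. By induction, $m_{2p}$ is at most the $p$th Catalan number times $(2\int_0^t\tn\Phi^2)^p$. Let $p\to\infty$.
\end{proof}

\section{Upper Bounds: The Rank Inequality at Every Scale}

\begin{proof}[Proof of Theorem \ref{A}]
Regard $M_k(\mathbb C)^n$ as Euclidean space of dimension $N=2nk^2$, and let $v$ be the volume of a ball of radius $\rho$ in it. Then $v\le(2\pi e\rho^2/N)^{N/2}$. A centered Gaussian vector with variance $\rho^2/9N$ in each coordinate consists of $n$ Ginibre matrices whose operator norms tend to $2\epsilon/3$. Its density is at most $(9N/2\pi\rho^2)^{N/2}$. Hence, for large $k$, an open $\|\cdot\|_\infty$-ball of radius $\epsilon$ has volume at least $\frac125^{-N}v$.

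Fix $\zeta>0$ and put
\[
\Pi=\exp\Bigl(k^2\Bigl(\int\log\max(t,\epsilon)\,d\nu(t)-\zeta\Bigr)\Bigr).
\]
Let $t_1(x),\dots,t_N(x)$ be the eigenvalues of $|DF(x)|$. By \cite[Proposition 3.12]{J}, the measures $k^{-2}\sum_i\delta_{t_i(x)}$ approach $\nu$ weakly, uniformly for $x\in\mathcal M_k(\mathcal O)$, as $\mathcal O$ shrinks. So we may assume that $\prod_i\max(t_i(x),\epsilon)\ge\Pi$ on $\mathcal M_k(\mathcal O)$.

Let $E\subset\mathcal M_k(\mathcal O)$ be a $2\rho$-separated set such that $F(E)$ lies in one ball of radius $\rho$. The open $\|\cdot\|_\infty$-balls of radius $\epsilon$ about the points of $E$ are disjoint. Call their union $U$ and consider
\[
\Psi(x)=(\epsilon x,F(x))\in\mathbb R^{N+2pk^2}.
\]
The image $\Psi(U)$ lies in a ball of radius $(R+2+\kappa)\rho\le4\kappa R\rho$. By \eqref{kappa}, each $t_i$ differs on a ball of $U$ by at most $\kappa\epsilon$ from its value at the center. The $N$-dimensional Jacobian of $\Psi$ on $U$ therefore satisfies
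\[
J\Psi=\prod_i(\epsilon^2+t_i^2)^{1/2}\ge(2\kappa)^{-N}\Pi.
\]

By the Cauchy--Binet formula, $J\Psi\le\sum_I|\det D\Psi_I|$, where $\Psi_I$ runs through the choices of $N$ coordinates of $\Psi$. There are at most $2^{N+2pk^2}$ choices. By B\'ezout's theorem, a point has at most $\kappa^N$ preimages under $\Psi_I$ at which $\det D\Psi_I\ne0$. The area formula now gives
\[
\#E\cdot\tfrac125^{-N}v\cdot(2\kappa)^{-N}\Pi\ \le\ \int_UJ\Psi\ \le\ 2^{N+2pk^2}\kappa^N(4\kappa R)^Nv.
\]
Thus $\#E\le2\cdot4^{pk^2}(80\kappa^3R)^N/\Pi$.

For small $\mathcal O$, the set $F(\mathcal M_k(\mathcal O))$ lies in any prescribed microstate space for $F(X)$ in the presence of $X$. Cover that space by $\rho$-balls, and apply the bound to the part of a maximal $2\rho$-separated subset of $\mathcal M_k(\mathcal O)$ lying over each ball. Take logarithms, pass to the limits, and let $\zeta\to0$.
\end{proof}

\section{Lower Bounds I: Removing Curvature}

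In this section $\eta>0$ is smaller than a universal constant, and $A$ is a connection with $|\Omega|\le2\eta$.

\subsection{Primitives from Infinity}

\begin{lemma}\label{prim}
There is a smooth, $\Gamma$-equivariant family $B(\cdot,\xi)$, $\xi\in S^2$, of skew-adjoint traceless $1$-forms such that, with $\mathcal E=d_AB-\Omega$,
\[
|B|\le C\eta,\qquad|d_\xi B|\le C\eta^{3/4},\qquad|\mathcal E|\le C\eta^{5/4},\qquad\|\mathcal D(\mathcal E,\mathcal E^*)\|^{1/2}\le C\eta^{9/8}.
\]
Here $d_\xi B(z,\cdot)$ is measured in the round metric at $z$, and the last bound holds at each $z$ on each pair of unit vectors.
\end{lemma}

\begin{proof}
We first smooth the curvature by the \v Cech--de Rham construction. Let $\rho_w(z)\ge0$ be a smooth, isometry-invariant kernel supported in $\operatorname{dist}(z,w)\le1$, with $\int\rho_w(z)\,dw=1$. For a $Q$-valued $1$-form $a$ put
\[
\theta[a]=\iint\Bigl(\int_w^{w'}a\Bigr)\,d\rho_w\wedge d\rho_{w'}\ dw\,dw'.
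\]
This $2$-form is closed and its $C^2$-norm is at most $C|a|$. It vanishes when $a$ is exact, because $\int d\rho_w\,dw=0$. With $T$ as in Lemma \ref{radial}, set
\[
B_0=\int\rho_wH_w\,dw-\iint\rho_w\,(T-1)\,d\rho_{w'}\ dw\,dw'.
\]
Then $|B_0|\le C\eta$. The covariant derivative of the first integral is $\Omega+\int d\rho_w\wedge H_w\,dw+O(\eta^2)$. Since $d_AT=H_wT-TH_{w'}=H_w-H_{w'}+O(\eta^2)$, that of the second is $\theta[a^z](z)+\int d\rho_w\wedge H_w\,dw+O(\eta^2)$. Therefore
\begin{equation}\label{B0}
d_AB_0(z)=\Omega(z)-\theta[a^z](z)+O(\eta^2).
\end{equation}

Next we integrate along rays. Let $V_\xi$ be the unit vector field pointing at $\xi$, and $\varphi_{\xi,r}$ its flow. Put $\ell=\eta^{-1/4}$ and
\[
\mathcal B_\xi a=-\int_0^\ell(1-r/\ell)\,\iota_{V_\xi}\varphi_{\xi,r}^*\theta[a]\,dr.
\]
Cartan's formula gives
\begin{equation}\label{cartan}
d\mathcal B_\xi a=\theta[a]-\frac1\ell\int_0^\ell\varphi_{\xi,r}^*\theta[a]\,dr.
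\end{equation}
Fix $z$ and write $f_r(\xi)=(\varphi_{\xi,r}^*\theta[a])(z)$. We claim that
\begin{equation}\label{fr}
\|\nabla_\xi^jf_r\|\le Ce^{(j-1)r}|a|,\qquad j=0,1,2.
\end{equation}
The flow preserves length along $V_\xi$ and contracts the orthogonal directions by $e^{-r}$. Pulling back a $2$-form thus gains a factor $e^{-r}$. If $k$ is a rotation about $z$, then $\varphi_{k\xi,r}=k\varphi_{\xi,r}k^{-1}$. So derivatives in $\xi$ are bounded combinations of pullbacks of Lie derivatives of $\theta[a]$ along the Killing fields of such rotations. At distance $r$ from $z$, these fields and their first two derivatives are $O(e^r)$. This proves \eqref{fr}.

It follows that $|\mathcal B_\xi a|\le C|a|$ and $|d_\xi\mathcal B_\xi a|\le C\ell|a|$. Integrating by parts so that the Laplacian falls on the factor with the smaller index, we also obtain $\|\mathcal D(f_r,f_{r'}^*)\|\le Ce^{-|r-r'|}|a|^2$. Hence the average $\bar f=\ell^{-1}\int_0^\ell f_r\,dr$ satisfies
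\begin{equation}\label{avg}
\|\bar f\|\le C|a|/\ell,\qquad\|\mathcal D(\bar f,\bar f^*)\|\le C|a|^2/\ell.
\end{equation}

Define $B_1(z,\xi)=(\mathcal B_\xi a^z)(z)$. Under a change of frame it transforms by conjugation. We may therefore compute $d_AB_1$ at $z_0$ in the radial frame from $z_0$. In this frame $A=a^{z_0}$, $A(z_0)=0$ and $P(\cdot,z_0)=1$. For a unit vector $v$ at $z_0$, let $q(w)$ be the derivative of $z\mapsto P(w,z)$ along $v$. Then $q(w)=-H_w(z_0)(v)$, so $|q|\le2\eta$. The derivative of $z\mapsto a^z$ along $v$ is $[a^{z_0},q]+dq$. The operator $\mathcal B_\xi$ kills $dq$, and $|[a^{z_0},q]|\le8\eta^2$. Consequently
\[
d_AB_1(z_0,\xi)=d(\mathcal B_\xi a^{z_0})(z_0)+\mathcal E_1(\xi),\qquad\|\mathcal E_1\|\le C\eta^2,\quad\|d_\xi\mathcal E_1\|\le C\ell\eta^2.
\]
By \eqref{B0}, \eqref{cartan} and \eqref{avg}, the family $B_0+B_1$ satisfies all four bounds. It is equivariant by construction. Take $B$ to be its skew-adjoint traceless part. This operation commutes with $d_A$ and fixes $\Omega$. It preserves the bounds up to a constant, since $B_1$ is already skew-adjoint and $B_0$ does not depend on $\xi$.
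\end{proof}

\subsection{Two Noises}

We spread a unit vector along a long stretch of the ray from $z$ to $\xi$. This is the usual device for showing that boundary representations are tempered (compare \cite{K}). Take upper half-space coordinates with $\xi=\infty$, $z=(x,e^s)$ and $w=(x',e^{s'})$. Put
\[
\chi(z,\xi,w)=\eta^{1/2}f\bigl(\eta(s'-s)\bigr)\,g\bigl(e^{-s'}(x'-x)\bigr),
\]
where $f\in C_c^\infty(1,2)$ and $g\in C_c^\infty(\mathbb R^2)$ are fixed real functions of $L^2$-norm one, and $g$ is radial. The formula is invariant under the stabilizer of $\infty$, so it defines a smooth isometry-invariant kernel. This kernel is supported in $\operatorname{dist}(z,w)\le C/\eta$. Direct computation gives $\int\chi^2dw=1$ and $\int|d\chi|^2dw\le C\eta^2$.

Set $\Theta=\chi(z,\xi,w)\,P(z,w)\otimes P(w,z)$. On integrands, $d_A$ acts as $d+\ad(A)$. Thus $d_A\Theta=(d\chi+\chi\ad(H_w))\,P(z,w)\otimes P(w,z)$, and for all $z,\xi$,
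\begin{equation}\label{theta}
\int\Theta\Theta^*dw=\int\|\Theta\|^2dw=1,\qquad\int\|d_A\Theta\|^2dw\le C\eta^2.
\end{equation}
Define two $1$-forms with values in integrands, and one with values in $Q$:
\[
\Xi_0=i\,(d_\xi d\beta)\,\Theta,\qquad\Xi_1=\tfrac i2\ad(d_\xi B)\,\Theta,\qquad\bar B(z)=\int B(z,\xi)\,d\omega_z(\xi).
\]
The forms $\Xi_0\#S_t$, $\Xi_1\#S_t$ and $\bar B$ are smooth, skew-adjoint, traceless and equivariant.

\begin{lemma}\label{noise}
We have
\[
\tn{\Xi_0}\le C,\quad\tn{d_A\Xi_0}\le C\eta,\quad\tn{\Xi_1}\le C\eta^{3/4},\quad\tn{d_A\Xi_1}\le C\eta^{9/8}.
\]
Moreover $\Xi_0\wedge\Xi_0=0$, and
\[
\bigl|\Xi_0\wedge\Xi_1+\Xi_1\wedge\Xi_0+d_A\bar B-\Omega\bigr|\le C\eta^{5/4}.
\]
\end{lemma}

\begin{proof}
The first three bounds follow from \eqref{theta}, Lemma \ref{prim} and the fact that $d\beta$ is closed. Since $\Omega$ does not depend on $\xi$, the form $d_A\Xi_1$ is the sum of $\frac i2\ad(d_\xi\mathcal E)\Theta$ and a term in which $d_A$ falls on $\Theta$. The first has norm at most $\sup\|\mathcal D(\mathcal E,\mathcal E^*)\|^{1/2}\le C\eta^{9/8}$. The second has norm at most $C\eta^{7/4}$.

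In an It\^o product at the point $z$, the unitaries $P(z,w)$ cancel and $\chi^2$ integrates to one. Using $\tau(B)=0$, we find for $v,v'\in T_z\HH$ that
\begin{align*}
\Xi_0(v)\,\Xi_0(v')&=-\mathcal D(d\beta(v),d\beta(v')),\\
\Xi_0(v)\,\Xi_1(v')&=\tfrac12\mathcal D(d\beta(v),B(v'))=-\Xi_1(v')\,\Xi_0(v).
\end{align*}
The first expression is symmetric, so $\Xi_0\wedge\Xi_0=0$. The two identities \eqref{poisson} give
\[
\Xi_0\wedge\Xi_1+\Xi_1\wedge\Xi_0=2\int d\beta\wedge B\,d\omega_z,\qquad
d_A\bar B=\int(d_AB-2\,d\beta\wedge B)\,d\omega_z.
\]
The sum is $\Omega+\int\mathcal E\,d\omega_z$.
\end{proof}

\subsection{The Iteration}

Let $A_0$ be a connection with $|\Omega_0|\le\eta$. Choose a rate $0\le\lambda\le\eta^{-1/8}$ and a step $\delta>0$. For $s\in\delta\mathbb Z_{\ge0}$ and $s\le t\le s+\delta$, define the $Q_t$-valued connection
\begin{equation}\label{scheme}
A_t=A_s+(\Xi_0-\lambda\Xi_1)\#(S_t-S_s)-\lambda(t-s)\bar B,
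\end{equation}
where $\Xi_0,\Xi_1,\bar B$ are built from $A_s$. This makes sense as long as $|\Omega_s|\le2\eta$.

\begin{lemma}\label{flow}
There is a universal $t_0>0$ with the following property. If $\delta$ is small in terms of $\eta$ alone, then \eqref{scheme} is defined whenever $t\le t_0$ and $\lambda t\le1$, and
\[
|A_t-A_0|\le C\sqrt t,\qquad|\Omega_t|\le e^{-\lambda t}|\Omega_0|+C\eta\sqrt t+C\eta^{5/4}.
\]
\end{lemma}

\begin{proof}
Suppose $|\Omega_s|\le2\eta$ at all grid times $s<t$. Put $\Xi=\Xi_0-\lambda\Xi_1$. Then $\tn\Xi\le C$ and $\lambda|\bar B|\le C$, so Lemma \ref{bdg} gives the first bound. It also shows that $A$ changes by at most $C\sqrt\delta$ within a step.

Apply It\^o's formula to $\Omega_t=dA_t+A_t\wedge A_t$ on the step starting at $s$. The martingale part has integrand $d_{A_t}\Xi=d_{A_s}\Xi+O(\sqrt\delta)$. By Lemma \ref{noise} its norm is at most $C\eta$ for small $\delta$. The same lemma shows that the drift is
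\[
\Xi\wedge\Xi-\lambda d_{A_t}\bar B=-\lambda\Omega_s+O(\lambda\eta^{5/4}+\lambda^2\eta^{3/2}+\sqrt\delta).
\]
In particular $|\Omega_t-\Omega_s|\le C\sqrt\delta$. For small $\delta$ the drift is therefore $-\lambda\Omega_t+O((1+\lambda)\eta^{5/4})$. Multiply by $e^{\lambda t}$, integrate, and apply Lemma \ref{bdg} at each point to each pair of unit vectors. This gives the second bound. For small $t_0$ and $\eta$ it is less than $2\eta$, so the induction over grid times continues.
\end{proof}

\begin{theorem}\label{flat}
Let $A$ be a $Q$-valued connection with $|\Omega|\le\eta$. After freely adjoining countably many copies of $S$ to $Q$, there is a continuous, skew-adjoint, equivariant $1$-form $A'$ such that
\[
|A'-A|\le C\eta^{1/16}
\]
and $A'$ is flat: its transport satisfies $P'(z,w)P'(w,w')=P'(z,w')$.
\end{theorem}

\begin{proof}
Run \eqref{scheme} with $\lambda=\eta^{-1/8}$ up to time $1/\lambda$. The connection moves by at most $C\eta^{1/16}$, and its curvature becomes at most $(e^{-1}+C\eta^{1/16})\eta\le\eta/2$. Repeat with $\eta/2,\eta/4,\dots$, using a new copy of $S$ each time. The displacements are summable. Hence the connections converge uniformly and their transports converge in norm. By Lemma \ref{radial}, the holonomy of every triangle tends to $1$.
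\end{proof}

\section{Lower Bounds II: Counting Microstates}

\subsection{A Flat Connection Which Moves Long Segments}

A change of frame of size $\sqrt t$ changes the transport along any segment by $O(\sqrt t)$, however long the segment is. The next lemma produces a flat connection which changes it by much more.

\begin{lemma}\label{move}
Given $\Lambda\ge1$, there are $D\ge3$ and $t,\eta,\delta\in(0,1/8)$, depending only on $\Lambda$, with the following properties. Run \eqref{scheme} with $Q=\mathbb C$, $A_0=0$ and $\lambda=0$ up to time $t$, and put $I(z,w)=\int_z^wA_t$. Then Theorem \ref{flat} applies to $A_t$. It gives a flat $A'$ with $|A'|\le C\sqrt t$ such that, whenever $|\operatorname{dist}(z,w)-D|\le2$,
\[
\|P'(z,w)-1-I(z,w)\|\le\sqrt t,\qquad\|I(z,w)\|_2\ge\Lambda\sqrt t.
\]
\end{lemma}

\begin{proof}
If $r=\operatorname{dist}(z,w)$ and $\vartheta$ is the angle at $z$ between $w$ and $\xi$, then
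\[
b(\xi)=\beta_\xi(w)-\beta_\xi(z)=\log(\cosh r-\sinh r\cos\vartheta).
\]
As $r\to\infty$, $|d_\xi b|$ tends to $\cot(\vartheta/2)$, which is not square integrable on $S^2$. By Fatou's lemma we can choose $D$ so that $\mathcal D(b,b)^{1/2}\ge\Lambda+1$ for $r\ge D-2$. Next choose $t$ small in terms of $D$. Then choose $\eta\le1/D$ with $\eta^{1/16}\le t$, and finally a small $\delta$ dividing $t$.

Lemma \ref{flow} gives $|A_s|\le C\sqrt t$ and $|\Omega_s|\le\eta$ for $s\le t$. Theorem \ref{flat} then gives $|A'-A_t|\le Ct$. Expanding the transport to first order, we obtain $\|P'-1-I\|\le CD^2t\le\sqrt t$.

By \eqref{theta}, the ordinary derivative of $\Theta$ in $z$ has $L^2$-norm at most $C(\eta+\sqrt t)$ for each $\xi$. So at every time the integrand $\int_z^w\Xi_0$ of $I(z,w)$ is within $CD^2(\eta+\sqrt t)\le1$ of $i(d_\xi b)\Theta(z)$. The latter has $L^2$-norm $\mathcal D(b,b)^{1/2}$. The It\^o isometry finishes the proof.
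\end{proof}

The value of $\Lambda$ will be chosen at the end. Until then, constants $C$ do not depend on $\Lambda$.

Let $Q'$ be the algebra generated by all the Brownian motions used above, and let $\widetilde M=Q'\rtimes\Gamma$, with canonical unitaries $u_g$. Let $\mathcal H_0\subset\mathcal H$ consist of the functions supported where $w$ lies in a fixed fundamental domain. Then $\mathcal H=\bigoplus_gg\mathcal H_0$. Hence $\widetilde M$ is the free product of $L(\Gamma)$ and the algebra generated by the Brownian motions over $\mathcal H_0$. The latter is generated by a countable free semicircular family $\mathbf s$. We include in $\mathbf s$ the families
\[
\mathbf s_m=\bigl(\delta^{-1/2}(S_{(m+1)\delta}-S_{m\delta})(\phi)\bigr)_\phi,\qquad0\le m<t/\delta,
\]
where $S$ is the motion driving $A_t$ and $\phi$ runs through an orthonormal basis of $\mathcal H_0$.

Fix $o\in\HH$. By flatness and equivariance, $\pi(g)=P'(o,go)u_g$ is a representation of $\Gamma$. It satisfies $\tau(\pi(g))=0$ for $g\ne1$, so it extends to a trace-preserving embedding of $L(\Gamma)$.

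\subsection{Discretization}

Let $V=\vol(\Gamma\backslash\HH)$. Choose a $\Gamma$-invariant set $Y\subset\HH$ whose quotient is compact and has volume at least $(1-t)V$. Choose finitely many points $z_i$ in distinct orbits, and an equivariant Borel map $z\mapsto[z]$ from $Y$ to $\bigcup_i\Gamma z_i$ which moves points by at most $1$. Let $\mu(i)$ be the volume of $\{z:[z]=z_i\}$; we may assume it is positive.

An \emph{edge} is a triple $e=(i,g,j)$ with $g\in\Gamma$. For $r\in\{1,D\}$ give it the weight
\[
\mu_r(e)=\int_{[z]=z_i}\varsigma_{z,r}\{w\in Y:[w]=gz_j\}\,dz,
\]
where $\varsigma_{z,r}$ is the uniform probability measure on the sphere of radius $r$ about $z$. The measure $\mu_r$ has finite support and is invariant under $(i,g,j)\mapsto(j,g^{-1},i)$. Its marginals in $i$ and $j$ are at most $\mu$, and its mass is between $(1-2t)V$ and $V$. We consider only edges of positive weight. For a family $y=(y_e)$ write $\|y\|_{\mu_r}^2=\sum_e\mu_r(e)\|y_e\|_2^2$, and similarly for $\mu$. Put
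\[
u_e=u_g,\qquad I_e=I(z_i,gz_j),\qquad v_e=P'(z_i,gz_j)u_g=P'(z_i,o)\,\pi(g)\,P'(z_j,o)^*.
\]
With $\varrho=\sqrt{tV}$, Lemma \ref{move} gives
\begin{equation}\label{three}
\|v-u\|_{\mu_1}<C\varrho,\qquad\|vu^*-1-I\|_{\mu_D}<2\varrho,\qquad\|I\|_{\mu_D}>\Lambda\varrho/2.
\end{equation}

\begin{lemma}\label{schur}
We have $I=\sqrt\delta\sum_m\Psi_m\#\mathbf s_m$. The entries of the matrix $\Psi_m$ are norm limits of sums of tensors of polynomials in the $u_g$ and $\mathbf s_0,\dots,\mathbf s_{m-1}$. As a matrix over $\widetilde M\bar\otimes\widetilde M^{op}$ mapping $\ell^2$ to $\ell^2(\mu_D)$, it has norm at most a constant $K$ depending only on $\Lambda$.
\end{lemma}

\begin{proof}
Let $\Phi_e$ be the integrand of $I_e$ on the $m$th step. It satisfies $\int\|\Phi_e\|^2\le CD^2$, and it is supported where $w$ is within $C/\eta$ of the initial point $z_i$ of $e$. Since $S(g\phi)=u_gS(\phi)u_g^*$, the row of $\Psi_m$ indexed by $e$ is the sum over $g$ of $\Phi_e(g\,\cdot)(u_g\otimes u_g^*)$, restricted to the fundamental domain. Therefore
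\[
\|\mathrm{row}_e\,\mathrm{row}_{e'}^*\|\le CD^2\,\#\{g:\operatorname{dist}(z_i,gz_{i'})\le C/\eta\},
\]
where $z_{i'}$ is the initial point of $e'$. Sum over $e'$ with the weights $\mu_D(e')$. The marginal of $\mu_D$ is at most $\mu$, so the sum is at most $CD^2$ times the volume of a ball of radius $C/\eta+1$ in $\HH$. Call this number $K^2$ and apply the Schur test.
\end{proof}

\subsection{Random Matrices}

The group $\Gamma$ is finitely generated and linear, hence residually finite. Replace the $u_g$ by the regular representations of the finite quotients along a residual chain; $k$ will run through their orders. Replace $\mathbf s$ by independent GUE matrices. By Voiculescu's asymptotic freeness theorem \cite{V}, all joint moments converge in probability to those in $\widetilde M$.

Let $X$ be the unitary tuple of a finite generating set of $\Gamma$. Polynomial approximation and a diagonal argument give random unitaries $X^{(k)}$ and $p_i^{(k)}$ which model $\pi(X)$ and $P'(z_i,o)$, jointly with the matrices above. Choose a word $w_g$ for each $g$, and put
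\begin{equation}\label{vk}
v_e^{(k)}=p_i^{(k)}\,w_g(X^{(k)})\,p_j^{(k)*}.
\end{equation}
We continue to write $u_e$ for the deterministic matrices.

We model $I$ so as to keep its martingale structure. Approximate $\Psi_m$ in norm by finite matrices with polynomial entries, and evaluate these on the random matrices. This gives linear maps between Hilbert spaces of matrix tuples. Their singular value distributions converge in moments to that of the approximating matrix, which we may take to have norm less than $2K$. Truncating the singular values at $2K$ thus changes their value on an independent GUE tuple by $o(1)$ in probability. After a diagonal argument, $I$ is modeled by
\[
I^{(k)}=\sqrt\delta\sum_m\Psi_m^{(k)}G_m,\qquad\|\Psi_m^{(k)}\|\le2K.
\]
Here $G_m$ is a finite GUE tuple modeling part of $\mathbf s_m$, and $\Psi_m^{(k)}$ depends only on $G_0,\dots,G_{m-1}$.

\begin{lemma}\label{ball}
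If $b$ is deterministic and $\|b\|_{\mu_D}\ge\Lambda\varrho/2$, then
\[
\mathbb P\bigl(\|I^{(k)}-b\|_{\mu_D}\le\tfrac12\|b\|_{\mu_D}\bigr)\le\exp\Bigl(-\frac{\Lambda^2Vk^2}{128K^2}\Bigr).
\]
\end{lemma}

\begin{proof}
Given the past, each of the $t/\delta$ summands of $\operatorname{Re}\langle I^{(k)},b\rangle$ is a centered Gaussian of variance at most $4K^2\delta\|b\|^2/k^2$. The event in question forces $\operatorname{Re}\langle I^{(k)},b\rangle\ge\|b\|^2/2$. By the exponential Markov inequality its probability is at most $\exp(-k^2\|b\|^2/32K^2t)$.
\end{proof}

The next lemma shows that few changes of frame nearly preserve $u$.

\begin{lemma}\label{gauge}
For each universal constant $C_0$, the set of families $q=(q_i)$ of $k\times k$ unitaries with $\|q_iu_e-u_eq_j\|_{\mu_1}\le C_0\varrho$ can be covered by $e^{o(k^2)}$ balls of radius $C\varrho$ for $\|\cdot\|_\mu$.
\end{lemma}

\begin{proof}
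Define a self-adjoint contraction $T_k$ on $\ell^2(\mu;M_k(\mathbb C))$ by
\[
\langle T_kq,q\rangle=\sum_e\mu_1(e)\,tr_k(q_i^*u_eq_ju_e^*).
\]
It is obtained from a fixed finite matrix $T$ over $\mathbb C\Gamma$ by letting $\Gamma$ act by conjugation. The normalized trace of conjugation by $u_g$ is $|tr_k(u_g)|^2$. So the spectral distribution of $T_k$ converges to that of $T$ in the regular representation. In that representation, $T$ is a compression of the operator on $L^2(\HH)$ which averages over spheres of radius $1$. The spherical transform of this operator is $\sin s/(s\sinh1)$, so its norm is $1/\sinh1<0.9$. Hence the spectral subspace $W_k$ of $T_k$ for $[0.9,1]$ has dimension $o(k^2)$.

For $q$ as in the statement,
\[
\langle(1-T_k)q,q\rangle\le\tfrac12\|q_iu_e-u_eq_j\|_{\mu_1}^2+2tV\le C\varrho^2.
\]
Thus $q$ lies within $C\varrho$ of the ball of radius $\sqrt V$ in $W_k$. That ball is covered by $(3/\sqrt t)^{2\dim W_k}$ balls of radius $\varrho$.
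\end{proof}

\begin{proof}[Proof of the lower bound in Theorem \ref{B}]
Choose $\epsilon>0$ so that $2\epsilon$ times the length of each word $w_g$ in \eqref{vk} is at most $\sqrt t$. Fix a neighborhood $\mathcal O$ of the distribution of $X$. Suppose $\mathcal M_k(\mathcal O)$ is covered by the $\epsilon$-neighborhoods of $N_k$ conjugacy classes.

Call an outcome \emph{good} if $X^{(k)}\in\mathcal M_k(\mathcal O)$ and $v^{(k)},I^{(k)}$ satisfy \eqref{three}. For large $k$ the good outcomes have probability at least $1/2$. Divide them into $N_k$ classes according to a neighborhood containing $X^{(k)}$.

Consider one class, and let $v^0$ be the value of $v^{(k)}$ at one of its outcomes. By \eqref{vk} and the choice of $\epsilon$, each outcome in the class has a family of unitaries $q$ with
\[
\|v_e^{(k)}-q_iv_e^0q_j^*\|_2\le\sqrt t\quad\text{for all edges }e.
\]
The first inequality in \eqref{three}, applied to both outcomes, gives $\|q_iu_e-u_eq_j\|_{\mu_1}\le C\varrho$. By Lemma \ref{gauge}, the class splits into $e^{o(k^2)}$ subclasses on each of which $q$ varies by at most $C\varrho$ in $\|\cdot\|_\mu$. The marginals of $\mu_D$ are at most $\mu$, so on a subclass $v^{(k)}$ varies by at most $C\varrho$ in $\|\cdot\|_{\mu_D}$. By the second inequality in \eqref{three}, $I^{(k)}$ then varies by at most $C_1\varrho$, where $C_1\ge1$ is universal and independent of $\Lambda$.

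Now fix $\Lambda=4C_1$. This makes $K$ universal. Let $b$ be a value of $I^{(k)}$ on a subclass. By the third inequality in \eqref{three}, the whole subclass lies in the event of Lemma \ref{ball}. Consequently
\[
\tfrac12\le N_k\,e^{o(k^2)}\exp\Bigl(-\frac{\Lambda^2Vk^2}{128K^2}\Bigr).
\]
Since $\mathcal O$ was arbitrary, $h(L(\Gamma))\ge h_\epsilon(X)\ge\Lambda^2V/128K^2$.
\end{proof}

\section{Applications to Group von Neumann Algebras}

\subsection{A Linear Upper Bound}

\begin{proposition}\label{linear}
Let $\Delta$ have a presentation with $n$ generators and relators of total length $l$. Let $\Gamma$ be a nontrivial, torsion-free, sofic quotient of $\Delta$. If the space of cocycles $Z^1(\Delta,\ell^2(\Gamma))$ has von Neumann dimension $1$, then $h(L(\Gamma))\le C(n+l)$.
\end{proposition}

\begin{proof}
Subdivide the relators so that each has length at most $3$. Give each occurrence of a generator its own letter, and identify the letters belonging to one generator by a chain of relators of length $2$. This presents $\Delta$ with $n'\le C(n+l)$ generators and at most $C(n+l)$ relators, and each generator occurs at most three times.

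Let $X$ be the corresponding unitary tuple in $L(\Gamma)$. Let $F$ consist of the polynomials $r-1$, for $r$ a relator, and $X_i^*X_i-1$. Then $F(X)=0$. Each row and column of $DF$ has boundedly many nonzero blocks, so \eqref{kappa} holds with $R=2$ and a universal $\kappa$.

By \cite[Proposition 3.27 and Remark 3.24]{J}, the nullity of $D^sF(X)$ is that of the Fox Jacobian of the presentation over $L(\Gamma)$; see also \cite{S2}. The kernel of this Jacobian is $Z^1(\Delta,\ell^2(\Gamma))$, so $\alpha=1$. The matrix $2D^sF(X)$ has entries in the integral group ring of the sofic group $\Gamma\times\Gamma^{op}$. By the determinant theorem of Elek and Szab\'o \cite{ES}, $\int_{(0,\infty)}\log(2t)\,d\nu(t)\ge0$. Theorem \ref{A} therefore gives, for small $\rho$,
\[
\KK_{2\rho}(X)\le\log(\sqrt{n'}/\rho)+C(n+l).
\]

It remains to subtract the contribution of conjugation. Some entry of $X$ is a Haar unitary. For small $\mathcal O$ and large $k$, the $\rho$-neighborhood of the conjugacy class of the corresponding entry of any unitary microstate has Haar measure at least $1/2$ in $U(k)$. A ball of radius $5\rho$ has Haar measure at most $(C\rho)^{k^2}$ \cite{Sz}. So each orbit of unitary microstates contains a $4\rho$-separated set of size at least $(c/\rho)^{k^2}$. Apply this to a maximal $4\rho$-separated family of orbits to get
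\[
\KK_{2\rho}(X)\ge h_{5\rho}(X)+\log(c/\rho).
\]
Combine the two inequalities and let $\rho\to0$.
\end{proof}

\begin{proof}[Proof of the upper bound in Theorem \ref{B}]
We use the theorem of J\o rgensen and Thurston, proved in detail in \cite{KR}. After truncating the cusps of $\Gamma\backslash\HH$ and drilling out some simple closed geodesics, one obtains a compact manifold which can be triangulated with at most $CV$ tetrahedra. Its fundamental group $\Delta$ thus has a presentation with $n+l\le CV$. The kernel of $\Delta\to\Gamma$ is normally generated by the meridians of the drilled geodesics.

Let $f\in Z^1(\Delta,\ell^2(\Gamma))$. A meridian $a$ acts trivially on $\ell^2(\Gamma)$ and commutes with a longitude $b$, whose image in $\Gamma$ has infinite order. From $f(ab)=f(ba)$ we get $(1-b)f(a)=0$, so $f(a)=0$. Hence $Z^1(\Delta,\ell^2(\Gamma))=Z^1(\Gamma,\ell^2(\Gamma))$. The dimension of this space is $1+\beta_1^{(2)}(\Gamma)$, which equals $1$ by \cite{LL}. Apply Proposition \ref{linear}.
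\end{proof}

\subsection{Distinguishing the Factors}

\begin{proof}[Proof of Corollary \ref{C}]
These lattices have infinite conjugacy classes, so their von Neumann algebras are $\mathrm{II}_1$ factors. Part (1) follows from Theorem \ref{B} and the invariance of $h$.

For a $\mathrm{II}_1$ factor $M$ and $s>0$ one has $h(M^s)=s^{-2}h(M)$ \cite{HJK2}. Since $0<h(L(\Gamma))<\infty$, this gives (2).

The group of a hyperbolic two-bridge knot has two generators and one relator. It is residually finite, hence sofic. It is left-orderable, as is every torsion-free one-relator group (see \cite[Example 7.2]{J}). The volumes of these knots are unbounded, because they are bounded below linearly in the twist number \cite{La}. Part (3) now follows from Theorem \ref{B}.
\end{proof}

\end{document}
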